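\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bw}{\mathbf{w}}

\title{Green Currents and Measures of Maximal Entropy for Polynomial Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $f:\C^k\to\C^k$, $k\geq2$, be a dominant polynomial map. We also regard $f$ as a meromorphic map of $\PP^k$, with dynamical degrees $\lambda_0,\dots,\lambda_k$. It is \emph{cohomologically hyperbolic} if one of them, say $\lambda$, is strictly larger than the others. Guedj \cite{G1} conjectured that such a map has a unique measure of entropy $\log\lambda$, and that this measure is mixing, is hyperbolic, and describes the distribution of the periodic points.

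The first step towards such a measure is a Green current. These currents were constructed for 1-regular maps in \cite{Si,DG,Ba}, under hypotheses on the invariant class. In the second step one must prevent the mass from escaping to infinity. This has been done when $\lambda=\lambda_k$ \cite{G2}, for automorphisms of $\C^2$ \cite{BS,BLS}, and for automorphisms of $\C^k$ with prescribed behavior at infinity \cite{Si,GS}. Diller, Dujardin and Guedj \cite{DDG} treated all polynomial maps of $\C^2$ with $\lambda_1>\lambda_2$, using the 1-regular compactifications of Favre and Jonsson \cite{FJ}. To our knowledge the problem has remained open for automorphisms of $\C^3$.

We carry out both steps in every dimension when $\lambda_1>\lambda_2$. We assume neither 1-regularity nor any condition on the indeterminacy set, and the coefficients are arbitrary complex numbers. Let $\omega$ be the Fubini--Study form.

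\begin{thm}\label{A}
Let $f:\C^k\to\C^k$ be a dominant polynomial map with $\lambda:=\lambda_1>\lambda_2$. Then $(f^n)^*\omega/\deg f^n$ converges on $\C^k$ to a current $T$ with locally bounded potential. For almost every complex line $\ell$, the averages
\begin{equation}\label{avg}
\frac1N\sum_{n=0}^{N-1}(f^n)_*(T\wedge[\ell])
\end{equation}
form a tight sequence of probability measures on $\C^k$. Every limit $\mu$ is invariant, and
\begin{itemize}
\item[(1)] $\log|P|\in L^1(\mu)$ for every polynomial $P\neq0$;
\item[(2)] $\mu$ has maximal entropy $h_\mu(f)=\log\lambda$;
\item[(3)] its Lyapunov exponents are finite and satisfy
$$\chi_1\geq\tfrac12\log\lambda_1>0>\tfrac12\log(\lambda_2/\lambda_1)\geq\chi_2\geq\dots\geq\chi_k.$$
\end{itemize}
\end{thm}

An invariant probability measure on $\C^k$ is \emph{adapted} if it integrates $\log^+\|x\|$ and $\log|\det Df|$. By (1), $\mu$ is adapted. We also prove a sharp upper bound for the number of periodic points. Together with a recent criterion of Luo and Zhou \cite{LZ}, it gives the following.

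\begin{thm}\label{B}
Let $f$ be as in Theorem \ref{A}. Then $\mu$ is the only adapted measure of entropy $\log\lambda$. In particular, \eqref{avg} converges and its limit does not depend on $\ell$. The measure $\mu$ is mixing, with Bernoulli natural extension. The map $f^n$ has $(1+o(1))\lambda^n$ isolated fixed points, all but $o(\lambda^n)$ of them are saddles, and they equidistribute towards $\mu$.
\end{thm}

For an automorphism of $\C^3$ we have $\lambda_3=1$, and passing to $f^{-1}$ exchanges $\lambda_1$ and $\lambda_2$. Hence:

\begin{cor}\label{C}
Every cohomologically hyperbolic polynomial automorphism of $\C^3$ has a unique adapted measure of maximal entropy $\log\max(\lambda_1,\lambda_2)$. This measure is hyperbolic and Bernoulli, and the saddle periodic points equidistribute towards it.
\end{cor}

Dimension three is optimal here. Consider the quadratic automorphisms of $\C^4$
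$$f_\tau(x_1,x_2,x_3,x_4)=\big(x_2,\ x_3,\ x_4,\ x_3(x_2-\tau x_3+x_4)-x_1\big).$$

\begin{thm}\label{D}
For $\tau$ in a dense $G_\delta$ subset of $[-2,2]$ the following hold.
\begin{itemize}
\item[(1)] $f_\tau$ is cohomologically hyperbolic: $\lambda_2=2$ and $\lambda_1=\lambda_3\leq\frac{1+\sqrt5}{2}$.
\item[(2)] No invariant probability measure on $\C^4$ of entropy $\log2$ integrates $\log^+\|Df_\tau\|$. In particular, none is adapted.
\item[(3)] The probability measures $4^{-n}(f_\tau^n)^*\omega^2\wedge(f_\tau^n)_*\omega^2$ tend to zero on compact subsets of $\C^4$ along a subsequence.
\end{itemize}
\end{thm}

Thus, within the class of adapted measures, Guedj's conjecture for polynomial automorphisms is true in dimension three and false in dimension four. We do not rule out non-adapted measures of maximal entropy in either case. Theorems \ref{A} and \ref{D} do not depend on \cite{LZ}.

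Section 2 collects the results we quote. In Section 3 we study an invariant valuation and use it to control the leading coefficients of $P\circ f^n$. In Section 4 we combine this with Siu's inequality to show that no mass escapes, which is the main step, and we construct $T$. Section 5 deals with entropy and completes the proof of Theorem \ref{A}. Theorems \ref{B} and \ref{D} are proved in Sections 6 and 7.

\section{Preliminaries}

We put $u(x):=\log(e+\|x\|)$, a psh function with $u\geq1$. We normalize $dd^c$ so that $dd^c\log|\zeta|$ is the Dirac mass at $0\in\C$.

\subsection{Degrees}
For a dominant rational map $g$ of $\PP^k$ let $\delta_j(g):=\int g^*\omega^j\wedge\omega^{k-j}$. Then $\delta_j(g\circ h)\leq\delta_j(g)\delta_j(h)$, and $\lambda_j=\lim\delta_j(f^n)^{1/n}$ \cite{RS}. We write $d_n:=\delta_1(f^n)=\deg f^n$, so that $d_n\geq\lambda_1^n$. The sequence $\lambda_j$ is log-concave. So if $\lambda=\lambda_1>\lambda_2$, there is $1<\theta<\lambda$ with
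\begin{equation}\label{small}
\delta_j(f^n)=O(\theta^n)\quad\text{for all }j\neq1.
\end{equation}
If $\phi_1,\phi_2$ are fixed rational functions and $z_3,\dots,z_k$ are linear forms, then
\begin{equation}\label{bez}
(\phi_1\circ f^n,\phi_2\circ f^n,z_3,\dots,z_k)\ \text{ has topological degree at most }C\delta_2(f^n),
\end{equation}
where $C=\deg\phi_1\deg\phi_2$. We use B\'ezout's inequality in the refined form of \cite[\S12.2--12.3]{Fu}, which allows excess components.

\subsection{Positivity}
Let $X$ be a projective manifold of dimension $k$. By the \emph{Hodge index theorem}, if $\Pi$ is a product of $k-2$ nef classes, then the form $(D,D')\mapsto D\cdot D'\cdot\Pi$ has at most one positive eigenvalue. By \emph{Siu's inequality} \cite[Theorem 2.2.15]{La}, if $D,A$ are nef $\mathbb Q$-divisors and $D^k>kD^{k-1}\cdot A$, then $D-A$ is big. We also need the following form of the Ohsawa--Takegoshi theorem.

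\begin{thm}[\cite{Oh}]\label{OT}
If $\varphi$ is psh on $\C^k$ and $\varphi(a)>-\infty$, there is an entire function $Q$ with $Q(a)=1$ and
$$\int_{\C^k}|Q|^2e^{-2\varphi}(1+\|x-a\|^2)^{-k-1}\leq C_ke^{-2\varphi(a)}.$$
\end{thm}

\subsection{Degree functions}
A \emph{degree function} is a map $v:\C[x_1,\dots,x_k]\to\mathbb R\cup\{-\infty\}$ such that $v(0)=-\infty$, $v=0$ on $\C^*$, and
$$v(PQ)=v(P)+v(Q),\qquad v(P+Q)\leq\max(v(P),v(Q)).$$
We use the topology of pointwise convergence. If $v$ is finite on nonzero polynomials, then $-v$ extends to a valuation of $\C(x)$. Elements with $\mathbb Q$-linearly independent values are algebraically independent, and their values generate the value group of the field they generate.

We will use Robinson's theorem \cite{Ro}: if $K\subset K'$ are algebraically closed, nontrivially valued fields, then a finite system of polynomial equations and comparisons of values, with coefficients in $K$, is solvable in $K$ as soon as it is solvable in $K'$.

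\subsection{Entropy}
Every invariant probability measure on $\C^k$ satisfies
\begin{equation}\label{gromov}
h_\mu(f)\leq\log\max_j\lambda_j
\end{equation}
by \cite{DS,G1}. If $\lambda_1>\lambda_2$, an ergodic adapted measure of entropy $\log\lambda_1$ satisfies the inequalities of Theorem \ref{A}(3), by De Th\'elin \cite{dT1}.

\begin{thm}[Yomdin's lemma \cite{Y,Gr}]\label{Y}
Let $g:[0,1]^p\to\C^k$ be of class $C^r$ and let $B$ be the unit ball. Then $g^{-1}(B)$ is covered by the images of at most $C(r,p,k)\max(1,\|D^rg\|)^{p/r}$ maps $\psi:[0,1]^p\to[0,1]^p$ of class $C^r$ such that $\|D^i\psi\|\leq1$ and $\|D^i(g\circ\psi)\|\leq1$ for $1\leq i\leq r$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{LZ}}]\label{LZ}
Let $f$ be a dominant meromorphic map of a compact K\"ahler manifold of dimension $k$, with a strictly largest dynamical degree $\lambda=\lambda_p$, $0<p<k$. Suppose that $f^n$ has at most $\lambda^n+o(\lambda^n)$ isolated fixed points whose orbits avoid the indeterminacy set, counted with multiplicity. Then there is at most one adapted measure of entropy $\log\lambda$. If such a measure $\mu$ exists, its natural extension is Bernoulli and $\lambda^{-n}\sum\delta_x\to\mu$. The sum may be taken over all these points or over the saddles among them.
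\end{thm}

In \cite{LZ} a measure is adapted if it integrates the logarithm of the distance to the union of the indeterminacy and critical sets. For a nonlinear polynomial map on $\PP^k$ this union consists of the hyperplane at infinity and $\{\det Df=0\}$. So the two definitions agree, by \L ojasiewicz's inequality.

\section{Dynamics at Infinity}

In Sections 3, 4 and 6 we assume that $\lambda=\lambda_1>\lambda_2$.

\subsection{The invariant valuation}
Invariant valuations were constructed by Favre and Jonsson for $k=2$ (see \cite{FJ}), and in higher dimension by Dang and Favre \cite{DF} and by Abboud and Xie \cite{AX}. The next proposition is essentially theirs. We include a direct proof, which rests on the Hodge index theorem as in \cite{BFJ,DF}.

\begin{prop}\label{w}
The limit $c:=\lim d_n/\lambda^n$ exists in $[1,\infty)$. For every polynomial $P\neq0$ the limit $w(P):=\lim\lambda^{-n}\deg(P\circ f^n)$ exists in $[0,\infty)$.
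\end{prop}

\begin{proof}
Let $g$ be either $f$ or a nonconstant polynomial, and put $a_n:=\deg(g\circ f^n)$. On a smooth model of $\PP^k$ resolving the maps $\mathrm{id}$, $f$, $f^{n+1}$ and $g\circ f^{n+1}$, let $L,L',B,A$ be the respective pull-backs of the hyperplane class. They are nef, and by the projection formula
$$\frac{A\cdot L^{k-1}}{B\cdot L^{k-1}}=\frac{a_{n+1}}{d_{n+1}},\qquad\frac{A\cdot L'^{k-1}}{B\cdot L'^{k-1}}=\frac{a_n}{d_n}.$$
The classes $CB-A$, $CL-L'$ and $CL'-L$ are pseudo-effective for some $C$ independent of $n$.

Fix $0\leq i\leq k-2$ and put $\langle D,D'\rangle:=D\cdot D'\cdot L^i\cdot L'^{k-2-i}$. Then $\langle B,L\rangle$ and $\langle B,L'\rangle$ are comparable to $d_{n+1}$. The products of $A$ and $B$ with each other and with themselves are $O(\theta^n)$ by \eqref{small}. Let $q:=\langle A,L\rangle/\langle B,L\rangle\in[0,C]$. The class $A-qB$ is orthogonal to $L$, and the form is negative semidefinite on $L^\perp$. By the Cauchy--Schwarz inequality, $\langle A-qB,L'\rangle=O(\theta^{n/2})$.

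So replacing one factor $L$ by $L'$ changes the ratio by $O(\theta^{n/2}\lambda^{-n})$. Hence $a_n/d_n$ converges exponentially fast. For $g=f$ the limit must be $\lambda$, so $d_n/\lambda^n$ converges. The case $g=P$ gives the second assertion.
\end{proof}

Clearly $w$ is a degree function, $w(P\circ f)=\lambda w(P)$, and $\max_iw(x_i)=c$. We fix a coordinate $t_1$ with $w(t_1)=c$.

\begin{lem}\label{res}
If $P,Q\neq0$ and $w(P)=w(Q)$, then $w(P-\gamma Q)<w(Q)$ for some $\gamma\in\C^*$.
\end{lem}

\begin{proof}
Otherwise $\phi:=P/Q$ satisfies $w(\phi-\gamma)=0$ for all $\gamma\in\C$. Then $w$ is trivial on the field $K:=\C(\phi\circ f^n)\neq\C$. By Noether normalization, the subring $K[x_1,\dots,x_k]$ of $\C(x)$ is finite over $K[z_1,\dots,z_{k-1}]$, where the $z_i$ are general complex linear forms.

The minimal polynomial of $t_1\circ f^n$ over $K(z)$ therefore has coefficients in $K[z]$. Let $D$ be the largest of their degrees. The ultrametric inequality gives $c\lambda^n=w(t_1\circ f^n)\leq cD$. After a general linear change of the $z_i$, this irreducible relation has degree $D$ in $z_1$. So by \eqref{bez},
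$$\lambda^n\leq D\leq[\C(x):\C(\phi\circ f^n,t_1\circ f^n,z_2,\dots,z_{k-1})]\leq C\delta_2(f^n).$$
This is impossible for large $n$.
\end{proof}

Choose polynomials $t_2,\dots,t_r$ so that the entries of $\bw:=(w(t_1),\dots,w(t_r))$ form a basis of the $\mathbb Q$-span of the values of $w$; necessarily $r\leq k$. For $P\neq0$ write $w(P)=m(P)\cdot\bw$ with $m(P)\in\mathbb Q^r$. By Lemma \ref{res} there is an identity
\begin{equation}\label{rel}
P^qt^\alpha=\gamma t^\beta+R,\qquad w(R)<w(t^\beta),
\end{equation}
with $q\geq1$, $\gamma\in\C^*$, $\alpha,\beta\in\mathbb N^r$ and $\beta-\alpha=q\,m(P)$. Let $M$ be the matrix with rows $m(t_i\circ f)$. Then $M\bw=\lambda\bw$.

\subsection{A trapping region}
We now show that $f$ behaves near $w$ like the monomial map with matrix $M$. The first lemma uses Demailly's approximation method \cite{De}.

\begin{lem}\label{upper}
For every polynomial $R\neq0$ and every $\epsilon>0$ there is a neighborhood $\cU$ of $w$ such that $v(R\circ f^j)\leq(w(R)+\epsilon)\lambda^j$ for all $v\in\cU$ and all $j\geq0$.
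\end{lem}

\begin{proof}
Fix $m>0$ and put $\varphi_j:=m\lambda^{-j}\log|R\circ f^j|$. Let $\mathcal H_j$ be the Hilbert space of entire functions $Q$ with $\int|Q|^2e^{-2\varphi_j}(1+\|x\|^2)^{-k-1}<\infty$. Pull this integral back by $f^n$. By Liouville's theorem, $(Q\circ f^n)\det Df^n$ is a polynomial of degree at most
$$m\lambda^{-j}\deg(R\circ f^{j+n})+(k+1)d_n.$$
For $n=0$ this shows that $Q$ is a polynomial whose degree is bounded independently of $j$. Letting $n\to\infty$ gives
\begin{equation}\label{wQ}
w(Q)\leq mw(R)+(k+1)c.
\end{equation}
So all the $\mathcal H_j$ lie in the span of finitely many nonzero polynomials $Q_i$ satisfying \eqref{wQ}.

Let $\varphi_j(a)>-\infty$. Theorem \ref{OT} gives $Q\in\mathcal H_j$ with $Q(a)=1$ and norm at most $C(1+\|a\|)^{k+1}e^{-\varphi_j(a)}$. Since $\mathcal H_j$ is finite dimensional, it follows that
$$\varphi_j\leq(k+1)\log(1+\|x\|)+\log\max_i|Q_i|+C_j\quad\text{on }\C^k.$$
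Hence every degree function $v$ satisfies
$$m\lambda^{-j}v(R\circ f^j)\leq(k+1)\max(0,v(x_1),\dots,v(x_k))+\max_iv(Q_i).$$
To see this we may assume that the left side is finite. Take a smooth projective model of the variety defined by the prime ideal $\{v=-\infty\}$, on which the fractional ideals $(1,x_1,\dots,x_k)$ and $(Q_i)_i$ are invertible. The first inequality says that a certain $\mathbb R$-divisor is effective, and the second follows by evaluating $v$ on its local equations.

If $v$ is close to $w$ on the $x_i$ and the $Q_i$, the right side is at most $mw(R)+2(k+1)c+1$. It remains to take $m$ large.
\end{proof}

We write $v(t)$ for the vector $(v(t_i))_i$.

\begin{lem}\label{trap}
There are $\epsilon>0$ and a neighborhood $\cU$ of $w$ with the following property. If $v\in\cU$ and $\|\lambda^{-j}M^jv(t)-\bw\|<\epsilon$ for all $j\geq0$, then $v(t\circ f^j)=M^jv(t)$ for all $j\geq0$.
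\end{lem}

\begin{proof}
Write \eqref{rel} for each $P=t_i\circ f$ and apply Lemma \ref{upper} to the nonzero remainders. Suppose that the formula holds for $j$. If $\epsilon$ is small, then $v(R\circ f^j)<v(t^\beta\circ f^j)$ in each of these identities. Composing them with $f^j$ gives the formula for $j+1$.
\end{proof}

\begin{prop}\label{M}
The eigenvalue $\lambda$ of $M$ is simple, and all the other eigenvalues have modulus at most $\lambda_2/\lambda<1$.
\end{prop}

\begin{proof}
We may assume $r\geq2$. It suffices to show that the $2\times2$ minors of $M^n$ are $O(\delta_2(f^n))$, for then $\bigwedge^2M$ has spectral radius at most $\lambda_2$.

Extend $w$ to an algebraic closure of $\C(x)$, and let $K$ be the algebraic closure of $\C(t_1,\dots,t_r)$ inside it. All the values of $w$ are attained on $K$. Consider the following conditions on a point $y$: $t_i(y)=t_i$ for all $i$, and $w(Q(y))=w(Q)$ for the finitely many polynomials $Q$ defining $\cU$. They hold for $y=x$. By Robinson's theorem they hold for some $y\in K^k$.

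This $y$ is the generic point of a variety $Y\subset\C^k$ of dimension $r$. The degree function $v(P):=w(P(y))$ extends to $\C(Y)$, and Lemma \ref{trap} gives $v(t\circ f^n)=M^n\bw$.

Let $\Delta\neq0$ be the minor of $M^n$ with rows $i,i'$ and columns $j,j'$. Consider the map $\Phi:Y\to\C^r$ with components $t_i\circ f^n$, $t_{i'}\circ f^n$, and $t_l$ for $l\neq j,j'$. Their values generate a lattice of covolume $|\Delta|$ relative to $\bigoplus\mathbb Zw(t_l)$. Both lattices lie in $v(\C(Y)^*)$. So the ramification index of $v$ over $\C(\Phi)$, and hence the degree of $\Phi$, is at least $|\Delta|$.

On the other hand, a general fiber of $(t_i\circ f^n,t_{i'}\circ f^n)$ in $\C^k$ has degree $O(\delta_2(f^n))$ by \eqref{bez}. Since $Y$ and the $t_l$ are fixed, B\'ezout's inequality gives $\deg\Phi=O(\delta_2(f^n))$.
\end{proof}

\begin{cor}\label{trap2}
There is a neighborhood $\cU$ of $w$ such that $v(h\circ f^j)>0$ for all $v\in\cU$, all $j\geq0$, and all affine functions $h$ with $w(h)=c$.
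\end{cor}

\begin{proof}
The matrices $\lambda^{-j}M^j$ are bounded. So Lemma \ref{trap} applies to every $v$ near $w$, and $\lambda^{-j}v(t_1\circ f^j)$ is uniformly close to $c$. By Lemma \ref{res}, $h=\gamma t_1+R$, where $\gamma\neq0$ and $R$ lies in the vector space of affine functions with $w<c$. Apply Lemma \ref{upper} to a basis of this space.
\end{proof}

\subsection{Leading coefficients}

\begin{prop}\label{lead}
For every $\xi$ in a nonempty Zariski open subset of $\C^k$ there is $\rho\in\mathbb R$ with the following property. Let $P\neq0$, and let $P_n$ be the top homogeneous part of $P\circ f^n$. Then
$$\log|P_n(\xi)|=\rho\deg(P\circ f^n)+O(1)\quad\text{as }n\to\infty.$$
\end{prop}

\begin{proof}
By \eqref{rel} and the definition of $w$, we have $P_n^qt_n^\alpha=\gamma t_n^\beta$ for large $n$. Here $t_n=(t_{i,n})_i$ collects the top homogeneous parts of the $t_i\circ f^n$. Choose $n_0$ such that this holds for $n\geq n_0$ when $P=t_i\circ f$, and let $\xi$ satisfy $\prod_it_{i,n_0}(\xi)\neq0$.

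By induction $t_{i,n}(\xi)\neq0$ for $n\geq n_0$. The vectors $\kappa_n:=(\log|t_{i,n}(\xi)|)_i$ and $\mathbf d_n:=(\deg t_{i,n})_i$ satisfy
$$\kappa_{n+1}=M\kappa_n+b,\qquad\mathbf d_{n+1}=M\mathbf d_n,$$
with $b$ constant. By Proposition \ref{M}, $\mathbf d_n=\lambda^n\bw+O(1)$ and $\kappa_n=\rho\lambda^n\bw+O(1)$ for some $\rho$. For any $P$ and large $n$ we have $\deg P_n=m(P)\cdot\mathbf d_n$ and $\log|P_n(\xi)|=m(P)\cdot\kappa_n+O(1)$. The assertion follows.
\end{proof}

\section{Green Currents}

\subsection{Two pointwise inequalities}
Let $b_n:=\sup_{\|x\|\leq1}\log^+\|f^n\|$. The Bernstein--Walsh inequality gives $\log^+\|f^n\|\leq b_n+d_n\log^+\|x\|$, so $b_{n+1}\leq b_n+d_nb_1$. Hence $b_n=O(\lambda^n)$, and
\begin{equation}\label{BW}
u\circ f^n\leq C\lambda^nu.
\end{equation}

The second inequality says that, away from a hypersurface, a point of an orbit can be large only if an earlier or a later point is larger. It is a pointwise variant of the recursive inequalities that Xie \cite{X} derived from Siu's inequality.

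\begin{lem}\label{siu}
Let $q\geq0$. For every sufficiently large $m$ there are a polynomial $P\neq0$ and constants $\epsilon,C>0$ such that, on $\C^k$,
$$4\,u\circ f^m\leq u+5\lambda^{-q}\log^+|t_1\circ f^{m+q}|-\epsilon\log|P|+C.$$
\end{lem}

\begin{proof}
Take a smooth compactification of $\C^k$ on which $\mathrm{id}$, $f^m$ and $t_1\circ f^{m+q}$ extend to morphisms to $\PP^k$, $\PP^k$ and $\PP^1$. Let $L,A,B$ be their polar divisors. They are nef, and $d_qA-B$ is effective. Fix a rational number $a\in(4\lambda^{-q},5\lambda^{-q})$ and put $D:=L+aB$. As $m\to\infty$,
\begin{align*}
D^k&\geq ka\,B\cdot L^{k-1}=(ka\lambda^qc+o(1))\lambda^m,\\
kD^{k-1}\cdot4A&=4kd_m+O\Big(\sum_{j\geq2}\delta_j(f^m)\Big)=(4kc+o(1))\lambda^m.
\end{align*}
So $D-4A$ is big for large $m$, and some multiple $\epsilon^{-1}(D-4A)$ has a nonzero section. The divisors lie at infinity, so this section is a polynomial $P$. It satisfies
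$$\epsilon\log|P|\leq u+a\log^+|t_1\circ f^{m+q}|-4\,u\circ f^m+C.\qedhere$$
\end{proof}

\subsection{No escape of mass}
Fix a line $\ell(\zeta)=p+\zeta\xi$ with $\xi$ as in Proposition \ref{lead}, and put $\phi_n:=f^n\circ\ell$. Fix a smooth subharmonic function $g\geq0$ on $\C$ with $g(z)=\log|z|$ for $|z|\geq2$. For large $N$ put
$$g_N:=\frac{g\circ t_1\circ\phi_N}{\deg(t_1\circ f^N)},\qquad\nu_N:=dd^cg_N.$$
Then $\nu_N$ is a smooth probability measure supported in $\{|t_1\circ\phi_N|\leq2\}$. By Proposition \ref{lead},
\begin{equation}\label{robin}
g_N(\zeta)=\rho_N+\int\log|\zeta-\zeta'|\,d\nu_N(\zeta'),\qquad\rho_N=\rho+O(\lambda^{-N}).
\end{equation}

\begin{prop}\label{tight}
For all large $N$ the following hold, with constants independent of $n$ and $N$.
\begin{itemize}
\item[(1)] For every $P\neq0$ there are $n_P$ and $C_P$ such that $\int\log|P\circ\phi_n|\,d\nu_N\geq-C_P$ for $n_P\leq n\leq N$.
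\item[(2)] $\int u\circ\phi_n\,d\nu_N\leq C_0$ for $0\leq n\leq N$.
\end{itemize}
\end{prop}

\begin{proof}
(1) For large $n$ the polynomial $P\circ\phi_n$ has leading coefficient $P_n(\xi)$. Let $\zeta_i$ be its roots. Since $g_N\geq0$, formula \eqref{robin} gives
$$\int\log|P\circ\phi_n|\,d\nu_N=\log|P_n(\xi)|+\sum_i(g_N(\zeta_i)-\rho_N)\geq(\rho-\rho_N)\deg P_n-C.$$
The right side is bounded because $\deg P_n=O(\lambda^n)$.

(2) Denote the integral by $h_n$ and let $H:=\max_{n\leq N}h_n<\infty$. Averaging \eqref{robin} over the unit circle and using \eqref{BW}, we see that $\int\log^+|\zeta|\,d\nu_N$ is bounded. By \eqref{BW} again, $h_n$ is bounded independently of $N$ for each fixed $n$.

Choose $q_0$ with $5\lambda^{-q_0}\leq1$, and then one $m$ for which Lemma \ref{siu} holds for all $q\leq q_0$. Let $n_1$ be the largest $n_P$ among the resulting polynomials. For $n_1+m\leq n\leq N$, take $q=\min(q_0,N-n)$, compose the inequality of the lemma with $\phi_{n-m}$, and integrate against $\nu_N$.

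The term containing $P$ is bounded above by (1). The term containing $t_1$ is at most $h_{n+q_0}$ if $q=q_0$. Otherwise $n+q=N$, and this term is at most $5\log2$. In both cases $4h_n\leq2H+C$. Hence $H\leq\max(C',H/2+C/4)$, and $H$ is bounded.
\end{proof}

\subsection{Construction of the current}

\begin{prop}\label{green}
The functions $d_n^{-1}u\circ f^n$ converge in $L^1_{loc}(\C^k)$ to a locally bounded psh function $G$. Put $T:=dd^cG$. For almost every line $\ell$, the slice $T\wedge[\ell]$ is a probability measure, and the difference between \eqref{avg} and
$$\mu_N:=\frac1N\sum_{n=0}^{N-1}(\phi_n)_*\nu_N$$
tends to zero against every $\chi\in C_c^\infty(\C^k)$.
\end{prop}

\begin{proof}
Fix $\ell$ as above, and write $\|\psi\|^2:=\int_\C d\psi\wedge d^c\psi$. For large $n$, the function $G_n:=d_n^{-1}u\circ\phi_n$ also has a representation of the form \eqref{robin}, with constant $\rho+O(\lambda^{-n})$. Let $n\leq N$. By the symmetry of the logarithmic kernel and Proposition \ref{tight},
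$$\int g_N\,dd^cG_n=\int G_n\,d\nu_N+O(\lambda^{-n})=O(\lambda^{-n}).$$
Put $\psi:=G_n-g_N$. Since $G_n$ and $g_N$ are nonnegative,
$$\|\psi\|^2=-\int\psi\,dd^c\psi\leq\int G_n\,d\nu_N+\int g_N\,dd^cG_n=O(\lambda^{-n}).$$
In particular $\|g_N-g_n\|=O(\lambda^{-n/2})$.

We also have $\int\psi\,d\nu_N=O(\lambda^{-n})$. For a fixed large $N_0$, the integrals of $\psi$ against $\nu_N$ and $\nu_{N_0}$ differ by at most $\|\psi\|\,\|g_N-g_{N_0}\|$. By the Poincar\'e inequality, $\psi$ is $O(\lambda^{-n/2})$ in $L^2(\PP^1)$. So $G_n$ and $g_N$ have a common limit $g_\infty$, with $\|g_\infty-g_N\|=O(\lambda^{-N/2})$. The measure $\nu:=dd^cg_\infty$ has mass one because $(\nu_N)$ is tight.

By \eqref{BW} and Fubini's theorem, the limit $G$ exists and is locally bounded, and $G\circ\ell=g_\infty$ for almost every $\ell$. Finally $d\chi\wedge d^c\chi\leq C\omega$, so $\|\chi\circ\phi_n\|^2\leq Cd_n$. Therefore
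$$\Big|\int\chi\circ\phi_n\,(d\nu-d\nu_N)\Big|\leq C\lambda^{(n-N)/2}.$$
Averaging over $n<N$ gives the last assertion.
\end{proof}

\section{Entropy}

We adapt the arguments of Bedford and Smillie \cite{BS} and Newhouse \cite{Ne}. Versions for meromorphic maps appear in \cite{dTV,dT2}, under a uniform integrability hypothesis. Here we only have a bound on $\int u$. We compensate by using very large dynamical balls near infinity.

\subsection{A covering lemma}
Let $\mathcal F$ be a family of polynomial maps of $\C^k$ with bounded degrees and bounded coefficients. An \emph{$(R,\epsilon)$-partition} $\cQ$ consists of the shells $\{R+j\leq u<R+j+1\}$, $j\geq0$, together with a finite Borel partition of $\{u<R\}$ into sets of diameter less than $\epsilon$. For $f\in\mathcal F$ put
$$\cQ_N:=\bigvee_{n=0}^Nf^{-n}\cQ,\qquad S_N(x):=\sum_{n=0}^Nu(f^n(x)).$$

Let $\cQ'$ be the finite partition obtained by merging all the shells. Suppose that a probability measure $\nu$ satisfies $\int u\,d\nu\leq C_0$, and let $p_j$ be the masses of the shells. From $-p\log p\leq2p\log(R+j)+(R+j)^{-2}$ we get, for $R\geq3$,
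\begin{equation}\label{tail}
H_\nu(\cQ\,|\,\cQ')\leq-\sum_jp_j\log p_j\leq2C_0\frac{\log R}{R}+\frac1{R-1}.
\end{equation}

\begin{lem}\label{cover}
For every $\eta>0$ there are $\epsilon,R_0,C>0$ with the following property. Let $f\in\mathcal F$, let $\cQ$ be an $(R,\epsilon)$-partition with $R\geq R_0$, and let $\Lambda\subset\C^k$ be an affine subspace of real dimension $p$. For $x\in\Lambda$, the set $\cQ_N(x)\cap\Lambda$ is covered by the images of at most $Ce^{\eta S_N(x)}$ maps $\sigma:[0,1]^p\to\Lambda$ of class $C^1$ such that
$$\|D(f^n\circ\sigma)\|\leq e^{u(f^n(x))+2}\qquad(0\leq n\leq N).$$
\end{lem}

\begin{proof}
We will choose integers $r$ and $m$, then a small $\epsilon$, and then $R_0\geq\max(m(m+1),\log\frac1\epsilon)$. Write $x_n:=f^n(x)$ and $u_n:=u(x_n)$. Put $\varrho_n:=\epsilon$ if $u_n<R$, and $\varrho_n:=e^{u_n+2}$ otherwise. Then $\cQ(x_n)\subset B(x_n,\varrho_n)$.

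We go from time $0$ to time $N$ in steps. From $n$ we move to $n'=n+m$ if $n+m\leq N$ and $u_n,\dots,u_{n+m}$ are all less than $m(m+1)$. Otherwise we move to $n'=n+1$. There are at most $S_N/m$ long steps and at most $m+S_N/m$ short ones. For each step put
$$F(y):=\varrho_{n'}^{-1}\big(f^{n'-n}(x_n+\varrho_ny)-x_{n'}\big),\qquad\|y\|\leq3k.$$
We claim that
\begin{equation}\label{der}
\|D^iF\|\leq\exp\Big(a\sum_{n\leq l<n'}u_l\Big)\qquad(1\leq i\leq r),
\end{equation}
where $a$ depends only on $\mathcal F$. For a long step and small $\epsilon$, the map $F$ is $C^r$-close to the linear map $Df^m(x_n)$, and \eqref{der} follows from the chain rule. For a short step with $u_n<R$ we use $\varrho_n\leq\min(1,\varrho_{n'})$. For a short step with $u_n\geq R$ we use $\varrho_{n'}^{-1}\leq1/\epsilon\leq e^{u_n}$. In the last two cases $a$ does not depend on $r$, because $D^if=0$ for $i>\deg f$.

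Start with boundedly many affine charts covering $B(x,\varrho_0)\cap\Lambda$. Suppose that at time $n$ the set $\cQ_N(x)\cap\Lambda$ is covered by charts $\sigma$ such that the derivatives of $g:=\varrho_n^{-1}(f^n\circ\sigma-x_n)$ of orders $1,\dots,r$ are bounded by $1$. Discarding charts that miss this set, we have $\|g\|\leq3k$. Apply Theorem \ref{Y} to $F\circ g$. It replaces each chart by at most $K\exp(\frac{2ka}r\sum_{n\leq l<n'}u_l)$ charts $\sigma\circ\psi$ with the same property at time $n'$, where $K=K(r,k)$.

The bounds on first derivatives at earlier times persist, since $\|D\psi\|\leq1$. At the times inside a long step they hold because $\epsilon$ is small. The final number of charts is at most $K^{m+1+2S_N/m}e^{2kaS_N/r}$. It suffices to take $r>4ka/\eta$ and $m>4(\log K)/\eta$.
\end{proof}

\subsection{Measures of maximal entropy}

\begin{proof}[Proof of Theorem \ref{A}]
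The convergence to $T$ follows from Proposition \ref{green}. By Proposition \ref{tight} the sequence $\mu_N$ is tight. Hence so is \eqref{avg}, and the two sequences have the same limits. A limit $\mu$ is invariant, and $\int u\,d\mu\leq C_0$.

Since $\log^+|P|\leq Cu$, Proposition \ref{tight} also bounds the integral of the negative part of $\log|P\circ\phi_n|$ for $n_P\leq n\leq N$. Lower semicontinuity gives (1).

Fix $\eta>0$. Choose $\cQ$ as in Lemma \ref{cover}, with $\mu$-null boundaries and with the right side of \eqref{tail} less than $\eta$. Regard $\nu_N$ as a measure on the line $\Lambda=\ell(\C)$. It is the pull-back of a fixed bounded form by $t_1\circ f^N$, divided by $\deg(t_1\circ f^N)\sim c\lambda^N$. So the lemma gives
$$\nu_N(\cQ_N(x))\leq C\lambda^{-N}\exp\big(\eta S_N(x)+2u(f^N(x))\big).$$
Take logarithms and integrate. By Proposition \ref{tight}(2) and \eqref{tail},
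$$H_{\nu_N}(\cQ'_N)\geq H_{\nu_N}(\cQ_N)-\eta(N+1)\geq N\log\lambda-\eta(C_0+1)(N+1)-C.$$
The partition $\cQ'$ is finite and has $\mu$-null boundaries. Misiurewicz's argument for the variational principle \cite{Mi} therefore gives $h_\mu(f)\geq\log\lambda-\eta(C_0+1)$. Together with \eqref{gromov} this proves (2).

By \eqref{gromov}, almost every ergodic component of $\mu$ has entropy $\log\lambda$, and by (1) almost every one is adapted. So (3) follows from \cite{dT1}.
\end{proof}

The same lemma gives the semicontinuity needed in Section 7.

\begin{prop}\label{usc}
Let $f_i\to f$ in $\mathcal F$, and let $\mu_i$ be $f_i$-invariant probability measures with $\int u\,d\mu_i\leq C_0$. If $\mu_i\to\mu$, then $\mu$ is $f$-invariant and $h_\mu(f)\geq\limsup h_{\mu_i}(f_i)$.
\end{prop}

\begin{proof}
Invariance follows from tightness. Fix $\eta$ and choose $\cQ$ as in the previous proof. We claim that
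\begin{equation}\label{loc}
h_{\mu_i}(f_i)\leq h_{\mu_i}(f_i,\cQ')+\eta(C_0+1).
\end{equation}
Let $\mathcal P$ be a finite partition with $\mu_i$-null boundaries, one of whose atoms contains $\{u\geq R'\}$ for some $R'\geq R$. The entropy is the supremum over such partitions.

Given $\delta>0$, cut each chart of Lemma \ref{cover} (with $\Lambda=\C^k$) into $C(\delta,R')$ small cubes. We obtain a refinement $\mathcal R$ of $\cQ_N$ with
$$H_{\mu_i}(\mathcal R\,|\,\cQ_N)\leq\eta C_0(N+1)+C.$$
For each of its atoms $E$ and each $n\leq N$, the set $f_i^n(E)$ either has diameter less than $\delta$ or lies in $\{u\geq R'\}$. Hence $H_{\mu_i}(f_i^{-n}\mathcal P\,|\,\mathcal R)$ is at most $\log\#\mathcal P$ times the measure of the $\delta$-neighborhood of the boundaries of $\mathcal P$. Let $N\to\infty$, then $\delta\to0$, and use \eqref{tail}. This proves \eqref{loc}.

For fixed $n$ we have $h_{\mu_i}(f_i,\cQ')\leq\frac1nH_{\mu_i}(\bigvee_{j<n}f_i^{-j}\cQ')$. The right side converges to the same expression for $(f,\mu)$. Now let $n\to\infty$ and $\eta\to0$.
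\end{proof}

\section{Periodic Points}

B\'ezout's inequality bounds the number of isolated fixed points of $f^n$ by $\sum_j\delta_j(f^n)\sim c\lambda^n$. To apply Theorem \ref{LZ} we must replace $c$ by $1$. We perturb a periodic orbit at two distant times and show that the losses of solutions at these two times are almost independent.

\begin{prop}\label{fix}
The map $f^n$ has at most $\lambda^n+o(\lambda^n)$ isolated fixed points in $\C^k$, counted with multiplicity.
\end{prop}

\begin{proof}
Write $n=a+b$ with $a=\lfloor n/2\rfloor$. Let $A,A'$ be very general square matrices of size $k+1$, and let $A_s:=I+sA$ and $A'_{s'}:=I+s'A'$ act on $\PP^k$. Put $y':=f^a(y)$ and $x':=f^b(x)$. Consider the system
\begin{equation}\label{sys}
x=A_s(y'),\qquad y=A'_{s'}(x'),\qquad(x,y,s,s')\in\C^{2k+2}.
\end{equation}
For $s=s'=0$ it defines the fixed points of $f^n$. For general $(s,s')$ its solutions are simple, by Kleiman's transversality theorem, and their number is
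$$E=\sum_j\delta_j(f^b\circ A_s\circ f^a)\geq d_ad_b.$$

Let $S$ be the normalization of $\PP^1\times\PP^1$ in the components of \eqref{sys} that dominate the $(s,s')$-plane. It is finite of degree $E$ over $\PP^1\times\PP^1$. For fixed $(x,y,s,s')$ with $ss'\neq0$, the system imposes $2k$ independent affine conditions on $(A,A')$. So the total space over all $(A,A')$ is irreducible, and monodromy permutes the components of $S$ transitively. They therefore contribute equally to all the intersection numbers below.

Let $\cU$ be as in Corollary \ref{trap2}, defined by a finite set $\mathcal P$ of nonzero polynomials. Fix $m>2+\max_{Q\in\mathcal P}\deg Q$. On a sufficiently high resolution of $S$, let $F,F'$ be the zero divisors of $s,s'$, and let $L,L'$ be the polar divisors of $y',x'$. Put
$$B:=\max(F,mL),\qquad Z:=B-mL,$$
and define $Z'$ in the same way from $F'$ and $L'$. Then $0\leq Z\leq F$. The divisor $B$ is nef, since it is the polar divisor of $(1/s,y_1'^m,\dots,y_k'^m)$.

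\emph{Step 1: $-Z^2\leq o(\lambda^n)$.} We have $-Z^2\leq2mB\cdot L\leq2m(F+mL)\cdot L$. Work on the product of $\PP^1\times\PP^1$ with the graphs of $f^b$ and $f^a$ in $\PP^k\times\PP^k$. Write $H_x$, $H_s$, etc.\ for the hyperplane classes. The system \eqref{sys} consists of $k$ equations of class $N:=H_x+H_{y'}+H_s$ and $k$ equations of class $N':=H_y+H_{x'}+H_{s'}$. By B\'ezout's inequality and \eqref{small},
$$(F+mL)\cdot L\leq mN^{k+2}\cdot N'^k\leq C\sum_{j=0}^{k-1}\delta_{j+1}(f^a)\delta_j(f^b)=o(\lambda^n).$$

\emph{Step 2: $Z\cdot F'\leq d_n+o(\lambda^n)$.} Use the first equation of \eqref{sys} to eliminate $x$. Let $W$ be a smooth model of $\PP^1\times\PP^k\ni(s,y)$ resolving $y'$, $x'$ and $B$, and define $Z$ on $W$ by the same formula. For general $s'$, the curve $\{y=A'_{s'}(x')\}\subset W$ has class $\sum_jH_y^{k-j}H_{x'}^j$, by Kleiman's theorem. Hence
$$Z\cdot F'\leq\sum_jZ\cdot H_y^{k-j}\cdot H_{x'}^j.$$
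Since $Z\leq F$, a term with $j\neq1$ is at most $\delta_j(f^a)\delta_j(f^b)=o(\lambda^n)$.

The term with $j=1$ is the degree of $Z$ on the curve
$$\{(s,\zeta):\ h\circ f^b\circ A_s\circ f^a\circ\ell(\zeta)=0\},$$
where $\ell$ is a general line and $h$ is a general affine function; in particular $w(h)=c$. Only branches along which $s\to0$ contribute. Those with $\zeta$ finite contribute at most the number of zeros of $h\circ f^n\circ\ell$, which is $d_n$.

Suppose that a branch with $\zeta\to\infty$ contributes. Then $|s|\,\|y'\|^m\to0$ along it. The point $x=A_s(y')$ satisfies $x-y'=O(|s|\,\|y'\|^2)$, so $Q(x)-Q(y')\to0$ for $Q\in\mathcal P$. Let $v(P)$ be the order of the pole of $P(x)$ on this branch, divided by $\lambda^a$ times the order of the pole of $\zeta$. Then $v$ is a degree function, and $v(Q)=\lambda^{-a}\deg(Q\circ f^a)$ for $Q\in\mathcal P$. So $v\in\cU$ if $n$ is large, and Corollary \ref{trap2} gives $v(h\circ f^b)>0$. But $h(f^b(x))$ vanishes identically on the branch, a contradiction.

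\emph{Step 3.} By symmetry, Steps 1 and 2 also apply to $Z'^2$ and $Z'\cdot F$. Replace $Z,Z'$ by their images on the normal surface $S$, and use Mumford's intersection product \cite{Mu}. This does not decrease their squares, and it does not change their products with $F$ and $F'$.

The two divisors now have no common component, so $Z\cdot Z'$ is a sum of nonnegative local terms. Near an isolated fixed point, \eqref{sys} is finite and flat over the $(s,s')$-plane, of degree equal to the multiplicity of the point. There $Z=F$ and $Z'=F'$. So the number to be estimated is at most $Z\cdot Z'$.

Write $Z=E^{-1}(Z\cdot F')F+R$ and $Z'=E^{-1}(Z'\cdot F)F'+R'$. Since $Z\cdot F=Z'\cdot F'=0$, the classes $R,R'$ are orthogonal to $F$ and $F'$ on each component of $S$. Moreover $R^2=Z^2$ and $R'^2=Z'^2$. By the Hodge index theorem and Step 1, $R\cdot R'=o(\lambda^n)$. Therefore
$$Z\cdot Z'\leq\frac{(d_n+o(\lambda^n))^2}{d_ad_b}+o(\lambda^n)=\lambda^n+o(\lambda^n).\qedhere$$
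\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We check the hypothesis of Theorem \ref{LZ} on $\PP^k$. Suppose that some periodic orbit at infinity avoids the indeterminacy set. Then no iterate of the top homogeneous part of $f$ vanishes identically. So $d_n=d_1^n=\lambda^n$, and the bound $\sum_j\delta_j(f^n)$ suffices. If there is no such orbit, Proposition \ref{fix} applies. Theorem \ref{A} provides an adapted measure of entropy $\log\lambda$, so all the assertions follow.
\end{proof}

\section{Quadratic Automorphisms of $\C^4$}

The orbits of $f_\tau$ correspond to the solutions of
\begin{equation}\label{rec}
x_{n+2}+x_{n-2}=x_n(x_{n-1}-\tau x_n+x_{n+1}).
\end{equation}
Call $\tau$ \emph{resonant} if $\tau=2\cos(\pi a/b)$ for some integers $0<a<b$. Equivalently, for some $b$ the linear problem
\begin{equation}\label{dir}
x_0=x_b=0,\qquad x_{n-1}-\tau x_n+x_{n+1}=0\quad(0<n<b)
\end{equation}
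has a nonzero solution. The resonant values form a countable dense subset of $[-2,2]$.

\begin{prop}\label{deg}
For all $\tau$ we have $\lambda_1=\lambda_3\leq\frac{1+\sqrt5}2$. If $\tau$ is not resonant, then $\delta_2(f_\tau^N)=2^N$ for all $N$. If $\tau$ is resonant, then $\lambda_2<2$.
\end{prop}

\begin{proof}
By \eqref{rec}, the degrees of the $x_n$ in the initial data are bounded by Fibonacci numbers. Reversing the coordinates conjugates $f_\tau$ to its inverse, so $\lambda_3=\lambda_1$.

Let $\Gamma_N\subset\C^{N+4}$ be defined by the equations \eqref{rec} for $1\leq n\leq N$, in the variables $x_{-1},\dots,x_{N+2}$. The first four coordinates identify $\Gamma_N$ with $\C^4$, and the last four are then given by $f_\tau^N$. So
$$\delta_2(f_\tau^N)\leq\deg\Gamma_N\leq2^N.$$

Suppose that $\tau$ is not resonant, and give general values to $x_{-1},x_0,x_{N+1},x_{N+2}$. We obtain $N$ quadratic equations in $N$ unknowns. A solution at infinity would satisfy $x_n(x_{n-1}-\tau x_n+x_{n+1})=0$ for $1\leq n\leq N$, with $x_0=x_{N+1}=0$. A maximal string of nonzero entries would then solve \eqref{dir}, which is impossible. So there are $2^N$ finite solutions, counted with multiplicity. They are cut out by two affine conditions on $x$ and two on $f_\tau^N(x)$. Hence $\delta_2(f_\tau^N)\geq2^N$.

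Suppose that $\tau$ is resonant, and take $N=5b$. Place five arbitrary solutions of \eqref{dir} end to end and extend by zero. This gives a linear $\PP^4$ at infinity which lies on all $N$ quadrics. It is not contained in the closure of $\Gamma_N$, whose part at infinity has dimension three. So the intersection of the quadrics has a second irreducible component. B\'ezout's inequality gives $\deg\Gamma_N<2^N$, and hence $\lambda_2\leq\delta_2(f_\tau^N)^{1/N}<2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Assertion (1) holds whenever $\tau$ is not resonant.

For $q\in\mathbb N$, let $\mathcal S_q$ be the set of $\tau\in[-2,2]$ for which $f_\tau$ has an invariant probability measure $\mu$ with $h_\mu(f_\tau)\geq\log2$ and $\int u\,d\mu\leq q$. This set is closed, by tightness and Proposition \ref{usc}. It contains no resonant value, by \eqref{gromov} and Proposition \ref{deg}. So it is nowhere dense.

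One entry of $Df_\tau$ is $x_3$, and all four coordinates have the same distribution under an invariant measure. So an invariant measure that integrates $\log^+\|Df_\tau\|$ also integrates $u$. Thus (2) holds outside $\bigcup_q\mathcal S_q$.

Let $\mu_{n,\tau}$ be the measure in (3). It has a smooth density depending continuously on $\tau$, and its mass is $4^{-n}\delta_2(f_\tau^{2n})$. This mass equals $1$ if $\tau$ is not resonant, and it tends to $0$ if $\tau$ is resonant. So the set
$$\mathcal O_q:=\{\tau:\ \mu_{n,\tau}(\|x\|\leq q)<1/q\ \text{ for some }n\geq q\}$$
is open and dense. The theorem holds for every nonresonant $\tau$ in $\bigcap_q(\mathcal O_q\setminus\mathcal S_q)$.
\end{proof}

The idea of choosing parameters extremely close to resonances goes back to the examples of Favre \cite{Fa} and Buff \cite{Bu} for birational maps of the plane. In those examples the resonance comes from a rotation on an invariant line. Here it comes from the Dirichlet problem \eqref{dir} and lowers the second dynamical degree.

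\begin{thebibliography}{DDG}

\bibitem[AX]{AX} M. Abboud and J. Xie, \emph{Dynamical degrees of twisted rational maps}, arXiv:2608.09275.

\bibitem[Ba]{Ba} T. Bayraktar, \emph{Green currents for meromorphic maps of compact K\"ahler manifolds}, J. Geom. Anal. 23 (2013).

\bibitem[BLS]{BLS} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV}, Invent. Math. 112 (1993).

\bibitem[BS]{BS} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. III}, Math. Ann. 294 (1992).

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. 141 (2008).

\bibitem[Bu]{Bu} X. Buff, \emph{Courants dynamiques pluripolaires}, Ann. Fac. Sci. Toulouse Math. 20 (2011).

\bibitem[DF]{DF} N.-B. Dang and C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. 194 (2021).

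\bibitem[De]{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[dT1]{dT1} H. De Th\'elin, \emph{Sur les exposants de Lyapounov des applications m\'eromorphes}, Invent. Math. 172 (2008).

\bibitem[dT2]{dT2} H. De Th\'elin, \emph{Un th\'eor\`eme de semi-continuit\'e pour l'entropie des applications m\'eromorphes}, arXiv:1312.5942.

\bibitem[dTV]{dTV} H. De Th\'elin and G. Vigny, \emph{Entropy of meromorphic maps and dynamics of birational maps}, M\'em. Soc. Math. Fr. 122 (2010).

\bibitem[DDG]{DDG} J. Diller, R. Dujardin and V. Guedj, \emph{Dynamics of meromorphic maps with small topological degree} II, Comment. Math. Helv. 86 (2011); III, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem[DG]{DG} J. Diller and V. Guedj, \emph{Regularity of dynamical Green's functions}, Trans. Amer. Math. Soc. 361 (2009).

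\bibitem[DS]{DS} T.-C. Dinh and N. Sibony, \emph{Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle}, Ann. of Math. 161 (2005).

\bibitem[Fa]{Fa} C. Favre, \emph{Points p\'eriodiques d'applications birationnelles de $\PP^2$}, Ann. Inst. Fourier 48 (1998).

\bibitem[FJ]{FJ} C. Favre and M. Jonsson, \emph{Dynamical compactifications of $\C^2$}, Ann. of Math. 173 (2011).

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Gr]{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987).

\bibitem[G1]{G1} V. Guedj, \emph{Entropie topologique des applications m\'eromorphes}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem[G2]{G2} V. Guedj, \emph{Ergodic properties of rational mappings with large topological degree}, Ann. of Math. 161 (2005).

\bibitem[GS]{GS} V. Guedj and N. Sibony, \emph{Dynamics of polynomial automorphisms of $\C^k$}, Ark. Mat. 40 (2002).

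\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LZ]{LZ} M. Luo and Q. Zhou, \emph{Measures of maximal entropy for meromorphic maps on compact K\"ahler manifolds}, arXiv:2610.28617.

\bibitem[Mi]{Mi} M. Misiurewicz, \emph{A short proof of the variational principle for a $\mathbb Z_+^N$ action on a compact space}, Ast\'erisque 40 (1976).

\bibitem[Mu]{Mu} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961).

\bibitem[Ne]{Ne} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989).

\bibitem[Oh]{Oh} T. Ohsawa, \emph{On the extension of $L^2$ holomorphic functions II}, Publ. Res. Inst. Math. Sci. 24 (1988).

\bibitem[Ro]{Ro} A. Robinson, \emph{Complete theories}, North-Holland, 1956.

\bibitem[RS]{RS} A. Russakovskii and B. Shiffman, \emph{Value distribution for sequences of rational mappings and complex dynamics}, Indiana Univ. Math. J. 46 (1997).

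\bibitem[Si]{Si} N. Sibony, \emph{Dynamique des applications rationnelles de $\PP^k$}, Panor. Synth\`eses 8 (1999).

\bibitem[X]{X} J. Xie, \emph{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.

\bibitem[Y]{Y} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}
\end{document}
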